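\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\hU}{\widehat U}
\newcommand{\hI}{\widehat I}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[An Edrei--Thoma theorem in arbitrary type]{Total positivity, spectral positivity, and an Edrei--Thoma theorem in arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the centralizer of a principal nilpotent element in the unipotent part of the loop group of a simple group $G$ of rank at least two. For $G=SL_m$ it consists of infinite Toeplitz matrices. We determine the elements of $X$ that preserve the totally nonnegative part of the affine flag variety.

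Our first theorem shows that this notion of total positivity is equivalent to a system of inequalities between eigenvalues, and also to a product formula of Edrei--Thoma type. There is one family of factors for each node of the Dynkin diagram, with parameters in the complex sector $|\arg\al|<\pi/h$. Our second theorem parametrizes the totally positive cells of the loop group attached to dominant translations by positive measures, one for each node. This gives an infinite-dimensional counterpart, in every Lie type, of the theorem of Lam and Rietsch.
\end{abstract}
\maketitle

\section{Introduction}

Fix a simple, simply connected complex algebraic group $G$ of rank $n\ge2$, with its split real form. Write $h$ for its Coxeter number and $I$ for its Dynkin diagram. Lam and Rietsch \cite{LR}, extending the type $A$ results of \cite{Rie}, proved that the totally nonnegative part of the centralizer of a principal nilpotent in such a group is homeomorphic to $\R_{\ge0}^n$. Their model was the theorem of Edrei and Thoma \cite{Edr,Tho}. It says that an infinite unitriangular Toeplitz matrix is totally nonnegative exactly when its symbol is
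\begin{equation}\label{e:classical}
f(z)=e^{\gamma z}\prod_k\frac{1+\beta_kz}{1-\al_kz},\qquad \gamma,\al_k,\beta_k\ge0,\quad \sum_k(\al_k+\beta_k)<\infty .
\end{equation}
The theorem of Lam and Rietsch holds in all types, but it is finite-dimensional and contains nothing like \eqref{e:classical}. The aim of this paper is to prove the infinite-dimensional theorem in all types.

We replace $G$ by its loop group, and let $X$ be the centralizer of a principal nilpotent $\Lambda$ in the unipotent part. This is the positive half of the principal Heisenberg group. We call a loop {\it totally nonnegative} if it preserves Lusztig's totally nonnegative part of the affine flag variety. In a finite-dimensional unipotent group the same definition gives the usual notion \cite[\S8]{Lus94}, which is the one used in \cite{LR}.

Our first main theorem (Theorem \ref{t:main}) states that the totally nonnegative elements of $X$ are exactly the products
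\begin{equation}\label{e:product}
g=\exp(\gamma\Lambda)\prod_{i\in I}\ \prod_{\al\in A_i}g_i(\al).
\end{equation}
Here $\gamma\ge0$, the $g_i(\al)$ are explicit rational loops, and each $A_i$ is a summable, conjugation invariant multiset in the sector $|\arg\al|<\pi/h$. The theorem also characterizes these elements by {\it spectral positivity}: for every complex value of the loop parameter, the moduli of the eigenvalues of $g$ are ordered by the same Weyl chamber as those of $\exp\Lambda$. For $SL_m$, the functions \eqref{e:classical} come from real parameters at the two end nodes. The other nodes and the complex parameters have no classical counterpart.

Our second main theorem (Theorem \ref{t:param}) concerns products of Chevalley generators in the loop group. The principal generalized minors of such a product have only real zeros, and these lie on the positive or the negative half-line according to the two-colouring of $I$. The zeros and the associated residues are global coordinates on the totally positive cell of a dominant translation.

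The proof runs as follows. Positivity of the canonical basis in the basic representation shows that certain ratios of minors are Stieltjes functions. Neighbouring nodes give analytic continuations to the complements of opposite half-lines, so a totally nonnegative $g\in X$ is meromorphic. Letting the powers of $g$ tend to infinity gives spectral positivity, and Blaschke factorization then gives \eqref{e:product}. For the converse we deform $\exp(\gamma\Lambda)$ to a finite product, show that no zero of a minor can leave the real axis, and apply the second theorem.

Lam and Pylyavskyy \cite{LP} studied loops in $GL_m$ by requiring all minors of a periodic matrix to be nonnegative. For Toeplitz matrices this leads back to \eqref{e:classical}. Other relatives of \eqref{e:classical} concern Schur $Q$-functions \cite{Naz,Mar}, and the passage from \cite{Rie} to infinite rank is studied in \cite{CR}. Sectors of opening $2\pi/m$ occur in the theory of generalized Hurwitz matrices \cite{HKK}. The coordinates in Theorem \ref{t:param} are those of \cite{FKMM} on spaces of based rational maps. These spaces are related to affine Richardson varieties, and to Hankel determinants, in \cite{FKR}. Measures on alternating half-lines are familiar in type $A$ from Nikishin systems \cite{Nik}. Products over Coxeter orbits like our $g_i(\al)$ appear in affine Toda theory \cite{Dor}. As in \cite{Rie,LR}, we identify two positive sets by showing that they are the same connected component of a real variety.

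All our loops converge near the origin. We do not treat divergent series, twisted loop groups, or rank one.

\section{Preliminaries and notation}

\subsection{Minors}
Let $B^\pm$ be opposite Borel subgroups of $G$ with unipotent radicals $U^\pm$ and intersection $T$. Let $e_i,f_i$ $(i\in I)$ be Chevalley generators. Each irreducible representation carries its Shapovalov form $\ip{\,,\,}$, which is bilinear, positive definite on real points, and makes $e_i$ adjoint to $f_i$. Let $\theta$ be the highest root and put $\hI=I\cup\{0\}$. Choose mutually adjoint real root vectors $e_0\in\mathfrak g_{-\theta}$ and $f_0\in\mathfrak g_\theta$ with $[f_0,e_0]=\theta^\vee$.

Let $V_i$ be the irreducible representation with lowest weight $-\omega_i$, and $v_i$ a real lowest weight vector of norm one. Put
\[
Q_i(g)=\ip{v_i,gv_i},\qquad R_i(g)=\ip{e_iv_i,gv_i},\qquad u_i=R_i/Q_i .
\]
The functions $Q_i$ and $R_i$ are sections of the same line bundle on $G/B^-$. The $Q_i$ cut out distinct prime divisors, whose complement is the big cell $U^+B^-/B^-$. On $U^+$ the function $u_i$ is the $i$-th simple root coordinate. The determinantal identity of \cite[Theorem 1.17]{FZ} implies:
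\begin{equation}\label{e:FZ}
\text{at a common zero of $Q_i$ and $R_i$, some $Q_j$ with $j$ adjacent to $i$ vanishes.}
\end{equation}
In particular $\{Q_i=R_i=0\}$ has codimension two.

\subsection{Loops}
Let $\hU$ be the group of $g(t)\in G(\R[[t]])$ which converge near $t=0$ and satisfy $g(0)\in U^+$. Limits in $\hU$ are taken coefficientwise. Put $x_i(a)=\exp(ae_i)$ for $i\in I$ and $x_0(a)=\exp(ate_0)$. Let $\Pp$ be the semigroup generated by the $x_j(a)$ with $j\in\hI$ and $a\ge0$. It is Zariski dense in $\hU$ modulo any power of $t$. It is also Zariski dense in $G$ over any field containing $\R(t)$.

Put $\zeta=e^{2\pi\sqrt{-1}/h}$. Let $\sigma$ be conjugation by $\zeta^{\rho^\vee}$, and let $\tau$ be complex conjugation. The {\it principal form} of a loop is
\[
\tilde g(z)=z^{\rho^\vee}g(z^h)z^{-\rho^\vee}.
\]
This identifies $\hU$ with the group of holomorphic germs satisfying
\begin{equation}\label{e:sym}
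\tilde g(0)=1,\qquad \tilde g(\zeta z)=\sigma\tilde g(z),\qquad \tilde g(\bar z)=\tau\tilde g(z).
\end{equation}
It makes no difference whether such a germ takes values in $G$ or in the adjoint group $G_{\rm ad}$. Throughout, $t=z^h$.

\section{Total positivity}

Let $\I\subset G(\R[[t]])$ be the preimage of $B^+$ and let $\B=G(\R((t)))/\I$ be the real affine flag variety. Its Schubert cells $C_w$ are indexed by the affine Weyl group. Put $y_i(a)=\exp(af_i)$ and $y_0(a)=\exp(at^{-1}f_0)$. We use the following properties of the totally nonnegative part $\B_{\ge0}$; see \cite{Lus19,BH1,BH2}. It contains the points $w\I$ and is stable under all $x_j(a)$ and $y_j(a)$ with $a\ge0$. If $(j_1,\dots,j_\ell)$ is a reduced word for $w$, then $\B_{\ge0}\cap\overline{C_w}$ is the closure of the set of points $y_{j_1}(a_1)\cdots y_{j_\ell}(a_\ell)\I$ with all $a_k>0$.

Each of these points lies in $\Pp\cdot w\I$. This follows by induction on $\ell$: move $y_{j_1}(a_1)$ to the right through an element of $\Pp$ by the rank one commutation relations, and use $y_j(a)w'\I=x_j(1/a)s_jw'\I$ for $s_jw'>w'$. Hence
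\begin{equation}\label{e:cell}
\B_{\ge0}\cap\overline{C_w}=\overline{\Pp\cdot w\I}.
\end{equation}

We call $g\in\hU$ {\it totally nonnegative} if $g\B_{\ge0}\subseteq\B_{\ge0}$. Such elements form a closed subsemigroup of $\hU$ containing $\Pp$.

Every $g\in\hU$ factors uniquely as $g=ub$ with $u\in U^+(\R[[t]])$, $b\in B^-(\R[[t]])$ and $b(0)=1$. We identify the flag $gB^-$ with $u$. Let $\Q$ be the closure of $\Pp B^-$ in $U^+(\R[[t]])$.

\begin{lem}\label{l:Q}
An element $g\in\hU$ is totally nonnegative if and only if $gpB^-\in\Q$ for all $p\in\Pp$.
\end{lem}
\begin{proof}
Let $\lambda$ be a regular dominant cocharacter and $w_N=t^{N\lambda}$. The factor $b$ above fixes $w_N\I$, so $C_{w_N}$ is the quotient of $U^+(\R[[t]])$ by $w_NU^+(\R[[t]])w_N^{-1}$. Thus $U^+(\R[[t]])$ is the inverse limit of the $C_{w_N}$. By \eqref{e:cell}, $gpB^-\in\Q$ if and only if $gpw_N\I\in\B_{\ge0}$ for all $N$. By \eqref{e:cell} again, this holds for all $p$ if and only if $g$ preserves every $\B_{\ge0}\cap\overline{C_{w_N}}$. These sets exhaust $\B_{\ge0}$.
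\end{proof}

\section{The centralizer of a principal nilpotent}

\subsection{The Coxeter plane}\label{s:Cox}
Define $a_j>0$ by $a_0=1$ and $\theta^\vee=\sum_{i\in I}a_i^2\al_i^\vee$. Put
\[
\Lambda=te_0+\sum_{i\in I}a_ie_i,\qquad E=\sum_{j\in\hI}a_je_j,\qquad E^*=\sum_{j\in\hI}a_jf_j .
\]
Then $\tilde\Lambda=zE$ and $[E,E^*]=0$. Any other positive coefficients give an equivalent problem, after conjugating by $T$ and rescaling $t$. Let $X$ be the centralizer of $\Lambda$ in $\hU$, and $X_{\ge0}$ the set of its totally nonnegative elements. For $\gamma\ge0$, Trotter's formula writes $\exp(\gamma\Lambda)$ as a limit of elements of $\Pp$, locally uniformly in $t\in\C$. So $\exp(\gamma\Lambda)\in X_{\ge0}$.

By Kostant \cite{Kos}, the centralizer of $E$ in $G_{\rm ad}$ is a maximal torus $T'$, on which $\sigma$ acts as a Coxeter element. The $\zeta$-eigenspace of $\sigma$ in its Lie algebra is $\C E$. Thus $X$ consists of the germs \eqref{e:sym} with values in $T'$. From now on, unless we say otherwise, roots and weights refer to $T'$. We write $y^\mu$ for the value of a character $\mu$ at $y$. Since $E^*$ is the Hermitian adjoint of $E$, we have $\mu(E^*)=\overline{\mu(E)}$.

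The elements $zE+\bar zE^*$ form the Coxeter plane of $\sigma$. By Steinberg's description of this plane \cite[\S\S3.17--3.19]{Hum}, the lines $\re z\beta(E)=0$, for $\beta$ a root, cut the $z$-plane into $2h$ equal sectors. Each sector determines a system of positive roots. The roots with $\re z\beta(E)=0$ on a given boundary ray are, up to sign, the simple roots in one class of the two-colouring of the Dynkin diagram. The two boundary rays give the two classes.

As $\tau$ defines the split form, it acts on the weights of $T'$ through an element of the Weyl group. This element acts on the Coxeter plane by $z\mapsto\bar z$, so the real axis is one of our lines. Hence
\[
S=\{0<\arg z<\pi/h\}
\]
is one of the sectors. Let $\al_i'$, $\omega_i'$ and $\varpi_i'$ be the corresponding simple roots, fundamental weights and fundamental coweights, numbered so that $\omega_i'$ is the highest weight of $V_i$. The boundary rays of $S$ are $L_+=\R_{>0}$ and $L_-=e^{\pi\sqrt{-1}/h}\R_{>0}$. Define $\ep_i=\pm1$ by the condition that $\re z\al_i'(E)$ vanishes on $L_{\ep_i}$. Adjacent nodes have opposite signs. The antiholomorphic symmetries $\tau_+=\tau$ and $\tau_-=\sigma\tau$ correspond to the reflections in $L_+$ and $L_-$. They act on weights by $\prod_{\ep_i=\pm1}s_{\al_i'}$, and they generate a dihedral group with fundamental domain $\overline S$.

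Let $\eta_i$ be the unit vector on $L_{-\ep_i}$, and put
\[
H_i=\ep_i\R_{>0},\qquad S_i=\{z\ne0:\ |\arg(z/\eta_i)|<\pi/h\}.
\]
The map $z\mapsto z^h$ sends $L_{\ep_i}$ onto $H_i$ and $S_i$ onto $\C\setminus\overline{H_i}$. Since $\tau_{-\ep_i}$ fixes $\omega_i'$, the number $\eta_i\omega_i'(E)$ is real, and by dominance it is positive. For $z\in S_i$, the weight $\omega_i'$ is the unique weight $\mu$ of $V_i$ that maximizes $\re z\mu(E)$.

\subsection{Minors on $X$}
Let $\pi_\mu$ be the projection of $V_i$ onto its $\mu$-weight space. For $p\in\Pp$ define polynomials
\[
C_\mu(z)=\ip{v_i,\pi_\mu\tilde p(z)v_i}.
\]
We have $\ip{v_i,E^*w}=a_i\ip{e_iv_i,w}$ for all $w\in V_i$. Therefore, for $g\in X$,
\begin{equation}\label{e:expand}
Q_i(gp)=\sum_\mu C_\mu\,\tilde g^\mu,\qquad
a_i\,z\,u_i(gp)=\frac{\sum_\mu\overline{\mu(E)}\,C_\mu\,\tilde g^\mu}{\sum_\mu C_\mu\,\tilde g^\mu}.
\end{equation}

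\begin{lem}\label{l:generic}
If $\mu$ is an extremal weight of $V_i$, then $C_\mu(0)\neq0$.
\end{lem}
\begin{proof}
The weight spaces are orthogonal for the Hermitian form, so $C_\mu(0)=\|\pi_\mu v_i\|^2$. The $\mu$-weight line is fixed by a Borel subgroup containing $T'$. Write this subgroup as $u\dot wB^+\dot w^{-1}u^{-1}$ with $u\in U^+$. Then $\operatorname{Ad}(u^{-1})E^*$ lies in $\operatorname{Ad}(\dot w)\mathfrak b^+$ and has a nonzero component along every $f_j$, $j\in I$. This forces $w=w_0$. So the line is spanned by $uv_i$, which is not orthogonal to $v_i$.
\end{proof}

\subsection{Elementary factors}
We call $g\in X$ {\it spectrally positive} if $\tilde g$ extends to a meromorphic map $\C\to T'$ such that, for every root $\beta$,
\begin{equation}\label{e:SP}
|\tilde g(z)^\beta|\ge1\quad\text{whenever}\quad\re z\beta(E)\ge0 .
\end{equation}
By symmetry and continuity it is enough to check \eqref{e:SP} for $z\in S$ and $\beta$ positive.

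Near a point $z_0\ne0$, a meromorphic map to $T'$ is $(z-z_0)^{-\mu}$ times a holomorphic map, for a unique coweight $\mu$. We call $\mu$ its {\it type} at $z_0$. We say that $\mu$ is {\it adapted} to $z_0$ if $\ip{\beta,\mu}\ge0$ whenever $\re z_0\beta(E)\ge0$. For $z_0\in\overline S$ the adapted coweights are
\begin{equation}\label{e:adapted}
\mu=\sum_i m_i\varpi_i',\qquad m_i\in\Z_{\ge0},\qquad m_i=0\text{ unless }z_0\in S_i .
\end{equation}
For $i\in I$ and $|\arg\al|<\pi/h$, define $g_i(\al)$ by its principal form
\begin{equation}\label{e:gi}
\tilde g_i(\al)(z)=\prod_{k=0}^{h-1}\Big(1-\frac{\al z}{\eta_i\zeta^k}\Big)^{-\sigma^k\varpi_i'} .
\end{equation}
It satisfies the first two conditions of \eqref{e:sym}, and its type at every point is adapted. The symmetry $\tau_{-\ep_i}$ carries $g_i(\al)$ to $g_i(\bar\al)$.

A {\it datum} consists of a number $\gamma\ge0$ and, for each $i\in I$, a finite or countable multiset $A_i$ of nonzero complex numbers with
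\[
|\arg\al|<\pi/h\ \ (\al\in A_i),\qquad \overline{A_i}=A_i,\qquad\sum_{\al\in A_i}|\al|<\infty .
\]
Here the bar is complex conjugation. For any datum, \eqref{e:product} converges to an element of $X$. By a {\it finite product} we mean the case where $\gamma=0$ and all $A_i$ are finite.

\begin{lem}\label{l:finite}
A finite product $b$ is spectrally positive. For each root $\beta$, the function $\tilde b^{-\beta}$ is a finite Blaschke product for the half-plane $\Pi_\beta=\{\re z\beta(E)>0\}$.
\end{lem}
\begin{proof}
The rational function $\tilde b^{-\beta}$ has no poles in $\Pi_\beta$, because all types are adapted. Each of the two rays bounding $\Pi_\beta$ is fixed pointwise by a conjugate of $\tau_+$ or $\tau_-$, and this symmetry sends $\beta$ to $-\beta$. Hence $|\tilde b^{-\beta}|=1$ on the boundary. Now apply the maximum principle.
\end{proof}

\section{Main results}

\begin{thm}\label{t:main}
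For $g\in X$ the following are equivalent.
\begin{enumerate}
\item[(TP)] $g$ is totally nonnegative.
\item[(SP)] $g$ is spectrally positive.
\item[(ET)] $g=\exp(\gamma\Lambda)\prod_{i\in I}\prod_{\al\in A_i}g_i(\al)$ for some datum $(\gamma,(A_i))$.
\end{enumerate}
The datum in {\rm(ET)} is unique.
\end{thm}

\begin{ex}
Let $G=SL_m$, so that $h=m$ and $\Lambda$ is the shift matrix. The elements of $X$ are the Toeplitz matrices $f(\Lambda)$, where $f$ is a real convergent series with $f(0)=1$, taken modulo multiplication by series in $z^m$. Put $\xi=e^{\pi\sqrt{-1}/m}$. The factors \eqref{e:gi} are
\[
f(z)=\prod_{l=1}^{k}\big(1-\al\,\xi^{\,k+1-2l}z\big)^{-1},\qquad 1\le k\le m-1 .
\]
For $k=1$ this is $(1-\al z)^{-1}$, and for $k=m-1$ it is equivalent to $1+\al z$. Condition (SP) says that $|f(z)/f(\zeta^lz)|\ge1$ whenever $\re z\ge\re\zeta^lz$. If $m\to\infty$ with $k$ or $m-k$ fixed, the sector shrinks to a ray and the factors become powers of those in \eqref{e:classical}.
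\end{ex}

\begin{cor}
\begin{enumerate}
\item The only elements of $X$ in the closure of $\Pp$ are the $\exp(\gamma\Lambda)$ with $\gamma\ge0$.
\item The elements of $X_{\ge0}$ with $\gamma=0$ and $|A_i|=k_i<\infty$ are parametrized by an open convex subset of $\R^{\sum k_i}$.
\end{enumerate}
\end{cor}
\begin{proof}
Along a convergent sequence in $\Pp$ the sum of the parameters is bounded, so the limit is entire and all $A_i$ are empty. For (2), encode $A_i$ by $\prod_{\al\in A_i}(1+\ep_i\al^ht)$. This runs over the real polynomials of degree $k_i$ with constant term $1$ that are positive on $H_i$.
\end{proof}

Let $\nu=\sum\nu_i\al_i^\vee$ be a dominant cocharacter of $T$. The translation $t^{-\nu}$ has length $\ell=2\sum\nu_i$. Choose a reduced word $(j_1,\dots,j_\ell)$ for it and put
\[
Z^\nu_{>0}=\{x_{j_1}(b_1)\cdots x_{j_\ell}(b_\ell):\ b_1,\dots,b_\ell>0\}.
\]
This is Lusztig's totally positive cell for $t^{-\nu}$. Let $\mathcal M^\nu$ be the space of $n$-tuples of rational functions of the form
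\begin{equation}\label{e:M}
\Big(\sum_{r=1}^{\nu_i}\frac{m_{i,r}}{1-\ep_is_{i,r}t}\Big)_{i\in I},\qquad m_{i,r}>0,\quad 0<s_{i,1}<\dots<s_{i,\nu_i}.
\end{equation}

\begin{thm}\label{t:param}
The map $p\mapsto(u_i(p))_{i\in I}$ is a homeomorphism $Z^\nu_{>0}\to\mathcal M^\nu$. For every $p\in\Pp$, all zeros of the polynomial $Q_i(p)$ are simple and lie on $H_i$.
\end{thm}

\section{Moment sequences}

Recall that a real sequence $(d_k)_{k\ge0}$ is the moment sequence of a positive measure on $[0,\infty)$ if and only if the Hankel matrices $(d_{a+b})$ and $(d_{a+b+1})$ are positive semidefinite \cite{Akh}. This is a closed condition.

\begin{prop}\label{p:moments}
Let $\phi\in\Q$ and write $u_i(\phi)=\sum c_kt^k$. Then $(\ep_i^kc_k)$ is the moment sequence of a positive measure $m$ on $[0,\infty)$. If the series converges near $0$, then
\[
u_i(\phi)=\int\frac{dm(s)}{1-\ep_ist}.
\]
This function is holomorphic on $\C\setminus\overline{H_i}$ and takes no negative real values there.
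\end{prop}

By Montel's theorem, the functions arising in this way form a normal family on $\C\setminus\overline{H_i}$, if we allow the limit $\infty$.

\begin{proof}
If the series converges then $m$ has compact support, and the last two statements follow. For the first it is enough to take $\phi=pB^-$ with $p\in\Pp$. We begin by proving it with some sign $\ep$, independent of $p$, in place of $\ep_i$.

We may assume that $G$ is simply-laced. Otherwise we use the standard foldings $B_n\subset D_{n+1}$, $C_n\subset A_{2n-1}$, $F_4\subset E_6$ and $G_2\subset D_4$. They preserve $x_0(a)$, send $\Pp$ into $\Pp$, and identify each $u_i$ with a coordinate of the same kind in the larger group.

In the next three paragraphs roots refer to $T$. Consider the basic representation of the affine Lie algebra. Its extremal weights are $\Lambda_0+\kappa-\frac12(\kappa,\kappa)\delta$, with $\kappa$ in the root lattice. Let $v_\kappa$ be the canonical basis vector of this weight. The Chevalley generators act with nonnegative coefficients in the canonical basis \cite[Theorem 22.1.7]{Lus93}. So $\ip{v_{\kappa'},pv_\kappa}$ is a polynomial with nonnegative coefficients in the parameters of $p$.

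Call $\kappa$ {\it low} if $(\kappa,\al)\le1$ for all positive roots $\al$. If $\kappa$ is low and $p=ub$ as in Section 3, then $b$ fixes $v_\kappa$. Given $s\ge0$ and $r\ge1$, choose $\kappa$ with $(\kappa,\al_i)=1-s-2r$ and $(\kappa,\al_j)\ll0$ for $j\ne i$. This is possible because $i$ has a neighbour. Then $\kappa,\kappa+\al_i,\dots,\kappa+r\al_i$ are low. Comparing weights gives
\[
\ip{v_{\kappa+r\al_i},pv_\kappa}=\frac1{r!}\Big\langle v_{\kappa+r\al_i},\Big(\sum_kc_k\,e_it^k\Big)^rv_\kappa\Big\rangle .
\]
Put $e_i(w)=\sum_ke_it^k\,w^{-k-1}$. By the Frenkel--Kac construction \cite{FK}, the corresponding matrix coefficient of $e_i(w_1)\cdots e_i(w_r)$ is $\pm\prod_aw_a^{(\kappa,\al_i)}\prod_{a<b}(w_a-w_b)^2$. Expanding the Vandermonde determinants, we get
\begin{equation}\label{e:Hankel}
\ip{v_{\kappa+r\al_i},pv_\kappa}=\pm\det(c_{s+a+b})_{0\le a,b<r}.
\end{equation}

We now find the sign. For $r=1$ we have $e_it^s\,v_\kappa=\epsilon_sv_{\kappa+\al_i}$ with $\epsilon_s=\pm1$. Since $\epsilon_sc_s\ge0$ on $\Pp$ and $c_s$ does not vanish identically there, $\epsilon_s$ is independent of $\kappa$. Also $\epsilon_0=1$. Choose an antidominant $\lambda$ in the root lattice with $(\lambda,\al_i)=-1$. Let $n_\lambda$ be the standard lift, along a reduced word, of the translation $\kappa\mapsto\kappa+\lambda$. Its inversions have the form $-\al+k\delta$ with $\al>0$ and $k\ge1$, and these pair nonnegatively with the weight of $v_\kappa$ when $\kappa$ is low. So on such a vector $n_\lambda$ acts by a sequence of maximal divided powers of lowering operators, and $n_\lambda v_\kappa=v_{\kappa+\lambda}$. On the other hand $\operatorname{Ad}(n_\lambda)(e_it^k)=\ep\,e_it^{k+1}$, with a sign $\ep$ independent of $k$. Hence $\epsilon_s=\ep^s$. The coefficient of $c_sc_{s+2}\cdots c_{s+2r-2}$ is $\epsilon_s\epsilon_{s+2}\cdots\epsilon_{s+2r-2}=\ep^{rs}$ on the left of \eqref{e:Hankel}, and it is $1$ in the determinant. Therefore
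\[
\ip{v_{\kappa+r\al_i},pv_\kappa}=\det(\ep^{s+a+b}c_{s+a+b})_{0\le a,b<r}.
\]

By Zariski density, any finitely many of these determinants are nonzero polynomials in the parameters of a long enough word. They are then strictly positive at positive parameters. Every $p\in\Pp$ is a limit of such products, so both Hankel matrices of $(\ep^kc_k)$ are positive semidefinite.

It remains to show that $\ep=\ep_i$, and for this we return to general $G$. By \eqref{e:expand} and Lemma \ref{l:generic}, as $N\to\infty$ the functions $u_i(\exp N\Lambda)$ converge on $S$ to $\overline{\omega_i'(E)}/(a_iz)$. Suppose that $\ep=-\ep_i$. Then these functions are real on $H_i$ and form a normal family on a domain containing $H_i$. By Vitali's theorem the limit is real on $L_{\ep_i}$. But the limit is real and nonzero on $L_{-\ep_i}$, and the two rays make an angle $\pi/h<\pi$. This is a contradiction.
\end{proof}

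\section{One direction of Theorem \ref{t:main}}

In this section we prove that (TP) implies (SP), and that (SP) implies (ET).

\begin{lem}\label{l:mero}
A totally nonnegative $g\in\hU$ extends to a meromorphic map $\C\to G_{\rm ad}$.
\end{lem}
\begin{proof}
Fix $i$. Let $\mathbb L$ be the field of convergent complex Laurent series, and $\mathbb F$ the subfield of those which continue meromorphically to $\C\setminus\overline{H_i}$. By Lemma \ref{l:Q} and Proposition \ref{p:moments}, $u_i(p'gp)\in\mathbb F$ for all $p,p'\in\Pp$. Consider the linear system over $\mathbb F$
\[
\ip{e_iv_i,p'Apv_i}=u_i(p'gp)\,\ip{v_i,p'Apv_i}\qquad(p,p'\in\Pp)
\]
in an unknown endomorphism $A$ of $V_i$.

Let $A$ be a solution over $\mathbb L$. By Zariski density,
\[
\frac{\ip{v_i,p'Apv_i}}{Q_i(p'gp)}=\frac{\ip{e_iv_i,p'Apv_i}}{R_i(p'gp)}
\]
as rational functions of $(p',p)\in G\times G$. This function is regular outside a set of codimension two, so it is regular. It descends to $B^+\backslash G\times G/B^-$, so it is constant. As $V_i$ is irreducible, $A$ is a multiple of $g$.

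Thus the line spanned by $g$ in $\operatorname{End}V_i$ is defined over $\mathbb F$, and $g\in G_{\rm ad}(\mathbb F)$. Apply this to two adjacent nodes. We obtain continuations of $g$ from a disc around $0$ to $\C\setminus\R_{\ge0}$ and to $\C\setminus\R_{\le0}$. They agree on the upper and lower half-planes, and so they glue.
\end{proof}

\begin{prop}
{\rm(TP)} implies {\rm(SP)}.
\end{prop}
\begin{proof}
Let $g\in X_{\ge0}$ and write $\log\tilde g=czE+O(z^2)$. Then $a_ic=u_i(g)(0)\ge0$. We may multiply $g$ by $\exp(\gamma\Lambda)$ and let $\gamma\to0$ at the end, so we assume $c>0$. By Lemma \ref{l:mero} each $\tilde g^\beta$ is meromorphic, and it is nonconstant. Hence the set $S^\circ\subset S$, where $\tilde g$ is holomorphic and $|\tilde g^\beta|\ne1$ for all roots $\beta$, is open and dense.

Fix $i$. For $z\in S^\circ$ there is a unique weight $\mu(z)$ of $V_i$ for which $|\tilde g(z)^\mu|$ is largest. It is extremal and locally constant in $z$. By \eqref{e:expand} with $p=1$, and Lemma \ref{l:generic},
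\[
a_i\,z\,u_i(g^N)\longrightarrow\overline{\mu(z)(E)}\qquad(N\to\infty,\ z\in S^\circ).
\]
All the $g^N$ are totally nonnegative, so the $u_i(g^N)$ form a normal family on $S$. By Vitali's theorem the limit is holomorphic on $S$. It is therefore constant.

For small $z$ on the bisector of $S$ we have $\mu(z)=\omega_i'$, because $c>0$. No other weight of $V_i$ takes the value $\omega_i'(E)$ at $E$. Hence $\mu(z)=\omega_i'$ on all of $S^\circ$, and in particular $|\tilde g^{\al_i'}|>1$ there. This holds for every $i$, which gives \eqref{e:SP}.
\end{proof}

\begin{prop}
{\rm(SP)} implies {\rm(ET)}, with a unique datum.
\end{prop}
\begin{proof}
By \eqref{e:SP} the type of $\tilde g$ at each $z_0\in\overline S\setminus\{0\}$ has the form \eqref{e:adapted}. Put $\eta_i/z_0$ into $A_i$ with multiplicity $m_i$. If it is not real, put in its conjugate with the same multiplicity. Since $\overline S$ is a fundamental domain, this is the only choice for which $\prod_i\prod_{\al\in A_i}g_i(\al)$ has the same types as $g$ everywhere.

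Let $\theta'$ be the highest root. On $\overline S$ we have $\re z\theta'(E)\ge c|z|$ for some $c>0$, since $\theta'$ involves simple roots of both colours. The function $\tilde g^{-\theta'}$ is bounded on $\Pi_{\theta'}$ and vanishes at $z_0$ to order at least $\sum m_i$. The Blaschke condition now gives $\sum_i\sum_{\al\in A_i}|\al|<\infty$.

Let $b$ be a finite, conjugation invariant part of our product. By Lemma \ref{l:finite}, $\tilde b^{-\beta}$ is a finite Blaschke product on $\Pi_\beta$, and its zeros are among those of $\tilde g^{-\beta}$. So $gb^{-1}$ again satisfies \eqref{e:SP}. In the limit, the quotient $g'$ of $g$ by the whole product is entire and satisfies \eqref{e:SP}.

For each root $\beta$, the entire function $\log\tilde g'^{\,\beta}$ has nonnegative real part on $\Pi_\beta$ and nonpositive real part on $\Pi_{-\beta}$. Such a function is linear. Hence $\tilde g'=\exp(zH)$ for some $H$. By \eqref{e:sym} we have $H=\gamma E$ with $\gamma$ real, and \eqref{e:SP} gives $\gamma\ge0$.
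\end{proof}

\section{Parametrizing the totally positive cells}

Let $\phi:\C\to G/B^-$ be a holomorphic map which commutes with complex conjugation and sends $0$ into the big cell. We call $\phi$ a {\it Stieltjes flag} if the following holds for every $i$. All zeros of $Q_i\circ\phi$ are simple and lie on $H_i$, and at each of them $u_i\circ\phi$ has a pole whose residue, in the variable $\ep_it$, is negative.

\begin{lem}\label{l:closed}
Let $\phi$ be a locally uniform limit of Stieltjes flags, with $\phi(0)$ in the big cell. Then $\phi$ is a Stieltjes flag.
\end{lem}
\begin{proof}
By Hurwitz's theorem the zeros of $Q_i\circ\phi$ lie on $H_i$. Let $t_0$ be one of them. If $j$ is adjacent to $i$ then $t_0\notin H_j$, so $R_i\circ\phi$ does not vanish at $t_0$, by \eqref{e:FZ}.

Suppose that $t_0$ is a multiple zero. Then two consecutive poles of $u_i$ for the approximating flags tend to $t_0$. Their residues have the same sign, so $u_i$ has a zero between them. This forces $R_i\circ\phi$ to vanish at $t_0$, a contradiction. So $t_0$ is simple. The residue is nonzero and is a limit of negative numbers.
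\end{proof}

A {\it based flag of degree} $\nu=\sum\nu_i\al_i^\vee$ is a real algebraic map $\phi:\mathbb P^1\to G/B^-$ such that $\phi(0)$ is in the big cell, $\phi(\infty)=B^-$, and $Q_i\circ\phi$ has $\nu_i$ zeros counted with multiplicity.

\begin{lem}\label{l:coords}
The map $\phi\mapsto(u_i\circ\phi)$ is a bijection from the based Stieltjes flags of degree $\nu$ onto $\mathcal M^\nu$.
\end{lem}
\begin{proof}
Write $\phi=uB^-$ with $u\in U^+(\R(t))$ and $u(\infty)=1$. If $\phi$ is Stieltjes, partial fractions show that $(u_i\circ\phi)\in\mathcal M^\nu$.

Given a point $(u_i)$ of $\mathcal M^\nu$ and $x\in\C$, let $J_x$ be the set of $i$ for which $u_i$ has a pole at $x$. No two elements of $J_x$ are adjacent. Hence the open subset of $G/B^-$ where $Q_j\ne0$ for all $j\notin J_x$ is the product of $(\mathbb P^1)^{J_x}$ and the unipotent radical of the corresponding parabolic subgroup. It follows that $uB^-$ is a Stieltjes flag with the given coordinates if and only if, for every $x$,
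\[
u\in U^+(\mathcal O_x)\prod_{i\in J_x}x_i(u_i),
\]
where $\mathcal O_x$ is the local ring at $x$. There is exactly one $u$ with these local classes and with $u(\infty)=1$. This follows from partial fractions, by induction along the central series of $U^+$.
\end{proof}

Put $\mathcal O_\infty=\R[[t^{-1}]]$ and let $\I^-\subset G(\mathcal O_\infty)$ be the preimage of $B^-$. For $\nu$ dominant, let $Z^\nu$ be the set of polynomial loops in $\hU\cap\I^-t^{-\nu}\I^-$. It is the set of real points of a smooth irreducible variety of dimension $\ell=2\sum\nu_i$, and the product $x_{j_1}(b_1)\cdots x_{j_\ell}(b_\ell)$ defines an open embedding of an $\ell$-dimensional torus into this variety; see \cite{Wil}.

So $Z^\nu_{>0}$ is open and Zariski dense in $Z^\nu$. It is also closed. Indeed $\sum b_k$ is the restriction of a continuous function on $\hU$, and if some $b_k$ is zero then the product lies in a smaller double coset.

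\begin{lem}\label{l:zastava}
For $\nu$ dominant, $p\mapsto pB^-$ is a bijection from $Z^\nu$ onto the based flags of degree $\nu$.
\end{lem}
\begin{proof}
As $\nu$ is dominant, the Iwahori factorization gives
\[
\I^-t^{-\nu}\I^-=U^+(t^{-1}\mathcal O_\infty)\;t^{-\nu}\,T(\mathcal O_\infty)\;U^-(\mathcal O_\infty).
\]
So a polynomial loop $p\in\hU$ lies in $Z^\nu$ if and only if $pB^-$ is based of degree $\nu$ and the $U^-$-factor in the Gauss decomposition of $p$ is regular at $\infty$.

Since $B^-$-torsors on the affine line are trivial, every based flag is $pB^-$ for some polynomial loop $p\in\hU$. This loop is unique up to right multiplication by $U^-(t\R[t])$. Every element of $U^-(\R((t^{-1})))$ is uniquely a product of an element of $U^-(\mathcal O_\infty)$ and an element of $U^-(t\R[t])$. So exactly one choice of $p$ lies in $Z^\nu$.
\end{proof}

\begin{prop}\label{p:cells}
For $\nu$ dominant, the based Stieltjes flags of degree $\nu$ are exactly the flags $pB^-$ with $p\in Z^\nu_{>0}$. Moreover $\exp(\gamma\Lambda)pB^-$ is a Stieltjes flag for all $p\in\Pp$ and $\gamma\ge0$.
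\end{prop}
\begin{proof}[Proof of Proposition \ref{p:cells} and Theorem \ref{t:param}]
Let $N^\nu\subset Z^\nu$ be the open set of those $p$ for which $pB^-$ is a Stieltjes flag. By Lemmas \ref{l:coords} and \ref{l:zastava}, the map $N^\nu\to\mathcal M^\nu$ is a continuous bijection between manifolds of dimension $\ell$. By invariance of domain it is a homeomorphism. In particular $N^\nu$ is nonempty and connected.

The condition that $Q_i(p)$ and $R_i(p)$ be coprime for all $i$ is Zariski open, and it holds on $N^\nu$. So it holds on a dense subset of $Z^\nu_{>0}$. For $p$ in this subset, $u_i(p)$ is a rational function with $\nu_i$ poles which vanishes at $\infty$. By Proposition \ref{p:moments} it has the form \eqref{e:M}, so $p\in N^\nu$. Lemma \ref{l:closed} now gives $Z^\nu_{>0}\subseteq N^\nu$. As $Z^\nu_{>0}$ is open and closed in $Z^\nu$, the two sets are equal.

Let $\lambda$ be regular dominant. Any word in $\hI$ is a subword of a reduced word for $t^{-N\lambda}$ once $N$ is large. So every $p\in\Pp$ is a limit of elements of $Z^{N\lambda}_{>0}$. The remaining statements follow from Lemma \ref{l:closed} and Trotter's formula.
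\end{proof}

\section{Completion of the proof of Theorem \ref{t:main}}

It remains to prove that (ET) implies (TP). Fix a finite product $b$, an element $p\in\Pp$ and a number $\gamma>0$. For $0\le s\le1$ let $g_s\in X$ have principal form
\[
\tilde g_s(z)=\exp(\gamma zE)\,\tilde b(sz),
\]
and put $\phi_s=g_spB^-$. This is a meromorphic, and hence holomorphic, map $\C\to G/B^-$. We will show that every $\phi_s$ is a Stieltjes flag.

\begin{lem}\label{l:cont}
The map $(s,t)\mapsto\phi_s(t)$ is continuous on $[0,1]\times\C$.
\end{lem}
\begin{proof}
We first show that for each $i$ the polynomial $C_{\omega_i'}$ has no zeros in $S_i$. By \eqref{e:expand}, it is the locally uniform limit on $S_i$ of
\[
e^{-Nz\omega_i'(E)}\,Q_i(\exp(N\Lambda)p)
\]
as $N\to\infty$. These functions have no zeros in $S_i$, by Proposition \ref{p:cells}. The limit is not identically zero, by Lemma \ref{l:generic}. So Hurwitz's theorem applies.

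We only have to check continuity at points $(s_0,z_0)$ where $\tilde b$ is singular at $s_0z_0$. By symmetry we may assume $z_0\in\overline S$. The type $\mu=\sum m_i\varpi_i'$ is as in \eqref{e:adapted}. So whenever $m_i>0$, the vector $\tilde p(z_0)v_i$ has a nonzero component of weight $\omega_i'$. This says that $\tilde p(z_0)B^-$ lies in the open attracting set of the action of $\epsilon^{-\mu}$ as $\epsilon\to0$. On that set the action extends regularly to $\epsilon=0$. Now take $\epsilon=sz-s_0z_0$.
\end{proof}

\begin{lem}\label{l:far}
There is a number $R$ with the following property. For all $s\in[0,1]$ and all $i$, every zero of $Q_i\circ\phi_s$ with $|t|>R$ is simple and lies on $H_i$, and the residue of $u_i\circ\phi_s$ there, in the variable $\ep_it$, is negative.
\end{lem}
\begin{proof}
Fix $i$. Put $\mu_0=\omega_i'$, $\mu_1=\mu_0-\al_i'$ and $L=L_{\ep_i}$, and let $\chi$ be the unit vector on $L$. The symmetry $\tau_{\ep_i}$ exchanges $\mu_0$ and $\mu_1$. Hence the rational function $C_{\mu_1}/C_{\mu_0}$ has modulus one on $L$, and so also at $\infty$. Define
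\[
D_s=\sum_\mu\frac{C_\mu}{C_{\mu_0}}\,\tilde g_s^{\,\mu-\mu_0},\qquad
M_s=\sum_\mu\overline{\mu(E)}\,\frac{C_\mu}{C_{\mu_0}}\,\tilde g_s^{\,\mu-\mu_0},\qquad
w_s=\frac{C_{\mu_1}}{C_{\mu_0}}\,\tilde g_s^{-\al_i'} .
\]
We work at large $|z|$ in the union $\Omega$ of $\overline S$ and a strip of any fixed width around $L$.

By Lemma \ref{l:finite}, on $\overline S$ we have
\begin{equation}\label{e:decay}
|\tilde g_s^{-\al_k'}|\le e^{-\gamma\re z\al_k'(E)}\le1\qquad(k\in I).
\end{equation}
Every weight $\mu\ne\mu_0,\mu_1$ of $V_i$ satisfies $\mu\le\mu_0-\al_i'-\al_j'$ for some $j$ adjacent to $i$. On $\overline S$ the function $\re z(\al_i'+\al_j')(E)$ is at least a positive multiple of $|z|$. So for these weights $\tilde g_s^{\,\mu-\mu_0}$ is exponentially small on $\overline S$. By symmetry, $\tilde g_s^{\,\mu-\mu_1}$ is exponentially small on the mirror image of $\overline S$ in $L$.

The rational function $\tilde b^{\al_i'}$ has modulus one on $L$. So on a thin sector around $L$ this function, its inverse and $z\frac{d}{dz}\log\tilde b^{\al_i'}$ are bounded. Altogether, for some $c>0$ and uniformly in $s$, we have on $\Omega$
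\begin{equation}\label{e:asym}
D_s=1+w_s+O(e^{-c|z|}),\qquad M_s=\overline{\mu_0(E)}+\overline{\mu_1(E)}\,w_s+O(e^{-c|z|}).
\end{equation}
The vector $\tilde g_s^{-\mu_0}\,\tilde g_s\tilde p\,v_i$ is holomorphic there, and it is nonzero because its $\mu_0$-component is nonzero. So the zeros of $Q_i\circ\phi_s$ are those of $D_s$. By \eqref{e:expand}, $a_i\,z\,(u_i\circ\phi_s)=M_s/D_s$.

Suppose that the lemma fails. Then there are $s_k\in[0,1]$ and zeros $z_k\in\overline S$ of $D_{s_k}$, with $|z_k|\to\infty$, at which its conclusion is false. By \eqref{e:asym} we have $w_{s_k}(z_k)\to-1$. By \eqref{e:decay} the $z_k$ stay within a bounded distance of $L$. Let $\chi r_k$ be the projection of $z_k$ to $L$, and write $z=\chi(r_k+\rho)$.

Put $a=\chi\,\al_i'(E)$, which is purely imaginary and nonzero. Pass to a subsequence along which $w_{s_k}(\chi r_k)$ tends to a limit $\kappa$, necessarily of modulus one. By the bound on the logarithmic derivative of $\tilde b^{\al_i'}$, the functions $w_{s_k}$ converge to $\kappa e^{-\gamma a\rho}$, locally uniformly in $\rho\in\C$. The zeros of $1+\kappa e^{-\gamma a\rho}$ are real and simple. The zeros of $D_{s_k}$ are symmetric about $L$, because $\phi_{s_k}$ is real. So Hurwitz's theorem shows that, for large $k$, the zero $z_k$ is simple and lies on $L$.

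Finally, at a zero of $1+\kappa e^{-\gamma a\rho}$ the limit of $M_{s_k}$ takes the value $\overline{\al_i'(E)}=-\chi a$, and the limit of $D_{s_k}$ has derivative $\gamma a$. So the residue of $a_i(r_k+\rho)\,(u_i\circ\phi_{s_k})$ in the variable $\rho$ tends to $-1/\gamma$. Since $\ep_it=(r_k+\rho)^h$ is increasing in $\rho$, the residue in $\ep_it$ is negative for large $k$. This contradicts the choice of $z_k$.
\end{proof}

\begin{prop}\label{p:bp}
If $b$ is a finite product and $p\in\Pp$, then $bpB^-$ is a Stieltjes flag.
\end{prop}
\begin{proof}
Let $J$ be the set of $s\in[0,1]$ for which $\phi_s$ is a Stieltjes flag. It contains $0$ by Proposition \ref{p:cells}, and it is closed by Lemmas \ref{l:closed} and \ref{l:cont}.

Let $s_0\in J$. Choose a circle $|t|=R'>R$ on which no $Q_i\circ\phi_{s_0}$ vanishes. For $s$ near $s_0$, the zeros inside this circle remain simple, and therefore real. They stay on $H_i$ and their residues keep their signs. The zeros outside the circle are covered by Lemma \ref{l:far}. So $J$ is open, and $J=[0,1]$.

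Thus $\exp(\gamma\Lambda)bpB^-$ is a Stieltjes flag for every $\gamma>0$. Let $\gamma\to0$ and apply Lemma \ref{l:closed}.
\end{proof}

\begin{proof}[Proof that {\rm(ET)} implies {\rm(TP)}]
The set $X_{\ge0}$ is a closed semigroup containing the elements $\exp(\gamma\Lambda)$, $\gamma\ge0$. So it is enough to treat a finite product $b$.

By Lemma \ref{l:finite}, $\tilde b$ is holomorphic at $z=\infty$. Its value there is fixed by the Coxeter element $\sigma$, so it has finite order, say $d$. The finite products with principal form $\tilde b(z)\tilde b(sz)^{d-1}$, for $s>0$, take the value $1$ at $\infty$, and they tend to $b$ as $s\to0$. We may therefore assume that $\tilde b(\infty)=1$. Then $\log\tilde b$ has only terms of negative principal degree at $\infty$. So $b(t)$ is holomorphic at $t=\infty$, with value in $U^-$.

Let $\lambda$ be regular dominant and let $p\in Z^{N\lambda}_{>0}$. Since $pB^-$ is a based flag, so is $bpB^-$. The degree $\nu$ of $bpB^-$ differs from $N\lambda$ by an amount bounded in terms of $b$, so $\nu$ is dominant for large $N$. By Proposition \ref{p:bp}, $bpB^-$ is a Stieltjes flag. By Proposition \ref{p:cells} it equals $p'B^-$ for some $p'\in Z^\nu_{>0}\subset\Pp$.

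Every element of $\Pp$ is a limit of such elements $p$, so $b\,\Pp B^-\subseteq\Q$. By Lemma \ref{l:Q}, $b$ is totally nonnegative.
\end{proof}

\end{document}
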